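# Classification of finite-time blow-up for the planar Keller–Segel equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe every finite-time singularity of the parabolic–elliptic Keller–Segel equation on $\mathbb R^2$, for arbitrary nonnegative $L^1$ data. The solution resolves, continuously in time, into finitely many rescaled steady states and a remainder that converges in $L^1$. At each blow-up point the self-similar positions of the bubbles converge to a single critical point of an explicit Coulomb energy. We determine the scale of every bubble, including the leading constant. In particular, every solution with mass in $(8\pi,16\pi]$ blows up at one point with the Herrero–Velázquez rate.

## 1. Introduction

We consider
$$\partial_tu=\Delta u-\nabla\cdot(uE[u]),\qquad E[u](x)=-\frac1{2\pi}\int_{\mathbb R^2}\frac{x-x'}{|x-x'|^2}u(x')\,dx',\tag{1.1}$$
with initial datum $0\le u_0\in L^1(\mathbb R^2)$ of mass $M$. The mild solution conserves mass, and it is smooth and bounded at each positive time. Its maximal time $T$ is finite exactly when $M>8\pi$, and then $\|u(t)\|_\infty\to\infty$ as $t\to T$ [21, 3]. The steady states are
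$$U_{\lambda,z}(x)=\frac{8\lambda^2}{(\lambda^2+|x-z|^2)^2},\qquad E[U_{\lambda,z}]=\nabla\log U_{\lambda,z}=-\frac{4(x-z)}{\lambda^2+|x-z|^2}.$$
They have mass $8\pi$. We write $U_\lambda=U_{\lambda,0}$ and $U=U_1$.

### Previous results

Solutions with $M<8\pi$ spread self-similarly [1]. For $M=8\pi$, Ghoul and Masmoudi [10] constructed solutions that concentrate in infinite time, and Dávila, del Pino, Dolbeault, Musso and Wei [9] proved that this behaviour is stable without symmetry. Buseghin and Collot [2] then showed that it holds for all critical data with finite second moment.

For $M>8\pi$, Velázquez [20] posed the problem of classifying all blow-up dynamics. The following is known.

* **One bubble.** There are solutions that concentrate $U_{\lambda(t)}$ with
$$\lambda(t)\sim 2e^{-1-\gamma/2}\sqrt{T-t}\;e^{-\sqrt{|\log(T-t)|/2}},\tag{1.2}$$
where $\gamma$ is Euler's constant. This goes back to Herrero and Velázquez [11]. Radial stability is due to Raphaël and Schweyer [16]. The sharp rate and nonradial stability are due to Collot, Ghoul, Masmoudi and Nguyen [7]. Examples with several blow-up points are given in [4].
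* **Collisions.** Seki, Sugiyama and Velázquez [17] formally derived singularities at which several bubbles collide. A symmetric two-bubble example is constructed in [8], with the scale determined up to a bounded factor.
* **All radial solutions.** Mizoguchi [15] proved (1.2) for every radial solution; see also [3]. The proof uses intersection numbers and is intrinsically radial.
* **General solutions.** Suzuki [19] proved that the blow-up set is finite and that each point receives a mass in $8\pi\mathbb N$; see [8, §1.1] for the statement on the plane. Chen, Li and Wang [5] showed that subsequential parabolic blow-up limits are sums of Dirac masses placed at critical points of the function $W$ below.

To our knowledge, no blow-up rate was known for general nonradial data in any range of masses.

### The result

For a configuration $\xi=(\xi_1,\dots,\xi_N)$ of distinct points of $\mathbb R^2$, put
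$$W(\xi)=\frac14\sum_j|\xi_j|^2-4\sum_{j<k}\log|\xi_j-\xi_k|,\qquad \mathcal L=\Delta+\Big(\frac y2-4\sum_j\frac{y-\xi_j}{|y-\xi_j|^2}\Big)\cdot\nabla .$$
Let $h_j$ be the continuous function that solves $\mathcal Lh_j=0$ away from the $\xi_k$, equals $1$ at $\xi_j$, and vanishes at the other $\xi_k$ and at infinity. We show in Section 5 that its mean on the circle $|y-\xi_k|=r$ has the form
$$h_j(\xi_k)-\tfrac1{32}K_{jk}(\xi)\,r^4+o(r^4),\tag{1.3}$$
and that the matrix $K(\xi)$ has positive eigenvalues. Let $\kappa(\xi)$ be the smallest one.

**Theorem 1.1.** *Let $0\le u_0\in L^1(\mathbb R^2)$ have mass $M>8\pi$, and put $s=-\log(T-t)$. There are a finite nonempty set $\mathcal S$ and a function $u_T\in L^1$, smooth and positive off $\mathcal S$, with the following properties.*

*To each $x_0\in\mathcal S$ there correspond an integer $N\ge1$, a critical point $p=(p_1,\dots,p_N)$ of $W$, and a curve of configurations $\xi(s)$, $s\ge s_0$, that has finite length and converges to $p$. Put*
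$$x_j(t)=x_0+\sqrt{T-t}\,\xi_j(s),\qquad \lambda_j(t)=c_j(p)\sqrt{T-t}\;e^{-\sqrt{\Sigma(s)/2}},\qquad \Sigma(s)=\int_{s_0}^s\kappa(\xi(s'))\,ds',$$
*where the constants $c_j(p)>0$ are given by (9.1) and depend only on $p$. Then the following hold as $t\to T$.*

*(a) The remainder $\tilde u(t)=u(t)-\sum_{x_0\in\mathcal S}\sum_{j}U_{\lambda_j(t),x_j(t)}$ converges to $u_T$ in $L^1$, and $\|\tilde u(t)\|_\infty=o(\|u(t)\|_\infty)$.*

*(b) For every bubble, $\lambda_j^2\,u(x_j+\lambda_j\,\cdot\,,t)\to U$ in $C^\infty_{\rm loc}$.*

*(c) Always $\Sigma(s)\sim\kappa(p)s$. If $p$ is nondegenerate modulo rotations, which is always the case for $N\le2$, then*
$$\lambda_j(t)\sim c_j(p)\sqrt{T-t}\;e^{-\sqrt{\kappa(p)|\log(T-t)|/2}}.$$

*(d) If $N=1$, then $p=0$, $\kappa(p)=1$ and $c_1(p)=2e^{-1-\gamma/2}$, so (1.2) holds.*

Thus there are no bubble towers, and all bubbles at one point have asymptotically proportional scales. The theorem does not assert that every critical point of $W$ occurs.

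Since $u_T>0$, the concentrated mass is strictly less than $M$. This gives the following consequence.

**Corollary 1.2.** *If $8\pi<M\le16\pi$, the solution blows up at exactly one point, with one bubble of scale (1.2), and*
$$\|u(t)\|_\infty\sim \frac{2e^{2+\gamma}}{T-t}\,e^{\sqrt{2|\log(T-t)|}} .$$

### Method

We use no approximate solution. We measure the distance of the self-similar solution from $N$ Dirac masses by an excess $\delta$.

A static coercivity estimate (Section 3) shows that the local free-energy dissipation is almost as small as $\delta$ (Section 4). Hence at most times each concentrated piece is a steady state up to a power of $\delta$. Moments of the solution then obey a linear equation with point sources, with errors $O(\delta^{7/6})$ (Sections 5 and 6). Positivity shows that $\delta$ is comparable to a slowly varying excess mass (Section 7). The rates follow from a finite system of ODEs (Sections 8 and 9).

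Besides standard linear elliptic and parabolic estimates and the Perron–Frobenius theorem, we use two results.

* **Chen–Li [6].** If $-\Delta v=e^v$ on $\mathbb R^2$ and $\int e^v<\infty$, then $e^v=U_{\lambda,z}$ for some $\lambda,z$.
* **Łojasiewicz [14].** Near a critical point $p$ of a real-analytic function $W$, one has $|W-W(p)|^{1-\theta}\le C|\nabla W|$ for some $\theta\in(0,\frac12)$.

Constants may depend on $u$, except in Section 3. We write $\langle y\rangle=(1+|y|^2)^{1/2}$. Derivatives of locally Lipschitz functions are taken almost everywhere.

## 2. Concentration at $N$ separated points

The results of this section are essentially known [18, 19, 5], and the arguments follow ideas from those works.

For $f\in L^1\cap L^\infty$ and $\varphi\in C^2$ with bounded derivatives, antisymmetry of the kernel gives
$$\int fE[f]\cdot\nabla\varphi=-\frac1{4\pi}\iint\frac{(\nabla\varphi(x)-\nabla\varphi(x'))\cdot(x-x')}{|x-x'|^2}f(x)f(x').\tag{2.1}$$
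In particular $\int fE[f]=0$, and for bounded $\varphi$,
$$\Big|\frac d{dt}\int u\varphi\Big|\le C(M)\|\nabla^2\varphi\|_\infty.\tag{2.2}$$

**Lemma 2.1.** *There are $m_*,c,C_k>0$, depending only on $M$, such that the following holds. If $R^2\le t_0<T$ and $\int_{B_R(z)}u(t_0)\le m_*$, then*
$$R^{2+k}|\nabla^ku|+R^{1+k}|\nabla^kE[u]|\le C_k\quad\text{for }|x-z|\le cR,\ |t-t_0|\le c^2R^2,\ t<T.$$

*Proof.* Scale so that $R=1$. Given $m_*$, (2.2) provides $c$ such that the mass in $B_{2c}(z)$ is at most $2m_*$ for $|t-t_0|\le4c^2$. Truncate this cylinder before time $T$, and let $\mathrm d$ be the parabolic distance to its parabolic boundary.

Suppose that $\max \mathrm d^2u>16$, and rescale at a maximum point so that $u(0,0)=1$. Then $u\le4$ on $B_2\times[-4,0]$, and so $|E[u]|\le C(M)$ on $B_1\times[-1,0]$. The local maximum estimate for linear equations gives $1\le C(M)m_*$, which is false for small $m_*$. Thus $\mathrm d^2u\le16$. Interior regularity gives the remaining bounds. ∎

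By (2.2), $u(t)$ is tight and converges weakly as $t\to T$ to a measure $\nu^T$ of mass $M$. Let $\mathcal S$ be the finite set of its atoms of mass at least $m_*$. By Lemma 2.1, outside any neighbourhood of $\mathcal S$ the solution stays bounded and extends smoothly to $t=T$. Hence $\mathcal S\neq\emptyset$, and $\nu^T$ has a density $u_T$ off $\mathcal S$. This density is positive by the strong maximum principle. Since $\partial_tu-\Delta u+E[u]\cdot\nabla u=u^2\geq0$, the minimum principle gives
$$u\ge c>0\quad\text{near }\mathcal S,\text{ for }T/2\le t<T.\tag{2.3}$$

Fix $x_0\in\mathcal S$, of mass $m_0$. Put $y=(x-x_0)/\sqrt{T-t}$ and $w(y,s)=(T-t)u(x,t)$. Then
$$\partial_sw=\Delta w-\nabla\cdot\big(w(E[w]+y/2)\big).\tag{2.4}$$
Given $r_0$, let $\chi=\zeta^4$, where $0\le\zeta\le1$ is smooth and radial, equals $1$ on $B_{r_0}$, and is positive exactly on $B_{2r_0}$.

**Proposition 2.2.** *We have $m_0=8\pi N$ with $N\in\mathbb N$. There are $r_0\in(0,\frac14)$, a compact set $\mathcal C$ of configurations with mutual distances at least $10r_0$, and a smooth curve $\xi:[s_0,\infty)\to\mathcal C$ with $|\dot\xi|\le C$, such that*
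$$w(s)-8\pi\sum_j\boldsymbol\delta_{\xi_j(s)}\to0\ \text{ vaguely},\qquad\int(y-\xi_j)\chi(y-\xi_j)\,w\,dy=0 .$$

*Proof.* By (2.1), $|\frac d{ds}\int w\varphi|\le C_\varphi$ for $\varphi\in C^2_c$. So every sequence $s_n\to\infty$ has a subsequence along which $w(s_n+s)\to\nu_s$ vaguely for all $s\in\mathbb R$, with $\nu_s$ vaguely continuous in $s$. Apply (2.2) on $[t,T)$ to a cutoff at scale $R\sqrt{T-t}$. This shows that $\nu_s$ has mass $m_0$ and that $\nu_s(|y|>R)\le CR^{-2}$.

By Lemma 2.1, $\nu$ is a classical solution of (2.4) near every $(y,s)$ with $\nu_s(\{y\})<m_*$. Also $|E[\nu_s]|\le C$ outside a fixed ball.

*There is no diffuse part.* Let $\varphi=f(|y|)$, where $f$ is smooth, convex, zero on $[0,R]$, positive beyond $R$, and eventually affine. For large $R$,
$$\Delta\varphi+(E[\nu_s]+y/2)\cdot\nabla\varphi\ge\tfrac14|y|f'\ge\tfrac14\varphi.$$
The tail bound justifies this test function and shows that $I(s)=\int\varphi\,d\nu_s$ is bounded. Since $\dot I\ge I/4$, we get $I\equiv0$. The complement of a finite set in the plane is connected, so the strong maximum principle shows that the smooth part of each $\nu_s$ vanishes. Thus $\nu_s$ consists of atoms in $\bar B_R$, each of mass at least $m_*$.

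*Each atom has mass $8\pi$.* Consider an atom of $\nu_{\bar s}$, of mass $m$, and a small ball $B$ around it. For $s$ near $\bar s$, a fixed annulus around $\partial B$ has mass less than $m_*$, hence zero mass. Test (2.4) with $1$, $y$ and $|y|^2$, multiplied by a cutoff that varies only inside this annulus. The kernel in (2.1) is then bounded, vanishes at infinity, and is continuous except on the diagonal of the annulus. So we can pass to the limit.

We find that $\nu_s(B)=m$, and that the second moment $V$ of $\nu_s|_B$ about its centre of mass $q$ satisfies
$$\dot V=4m-\frac{m^2}{2\pi}+2\int_B(y-q)\cdot\Big(\frac y2+E[\nu_s|_{B^c}]\Big)d\nu_s .$$
At $\bar s$ the function $V$ attains its minimum $0$, and the integral vanishes. Therefore $m=8\pi$.

So every limit point of $w(s)$ is $8\pi\sum_{j=1}^N\boldsymbol\delta_{q_j}$ with distinct $q_j\in\bar B_R$. The set of limit points is compact, so $|q_j-q_k|\ge11r_0$ for some fixed $r_0\in(0,\frac14)$. When $w(s)$ is close to such a measure, the map $z\mapsto\int(y-z)\chi(y-z)w\,dy$ is $C^1$-close to $8\pi(q_j-z)$ on $B_{r_0/2}(q_j)$. Its $s$-derivative is bounded. The implicit function theorem gives $\xi_j(s)$. ∎

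## 3. A static coercivity estimate

For a density $\rho$, let $J=\nabla\rho-\rho E[\rho]$. We show that $J$ controls the distance from $\rho$ to the steady states. This is similar in spirit to the nonlinear coercivity estimate of Kim, Kwon and Oh [13] for the Chern–Simons–Schrödinger energy.

For $\phi\in W^{1,1}(\mathbb R^2)$, Sobolev's inequality and the identity $\operatorname{div}(x/|x|)=1/|x|$ give
$$\|\phi\|_2\le\|\nabla\phi\|_1,\qquad2\pi\|E[\phi]\|_\infty\le\sup_z\int\frac{|\phi|}{|x-z|}\le\|\nabla\phi\|_1.\tag{3.1}$$
For a steady state $\mathcal U$ and a vector field $\mathbf X$, integration by parts gives
$$\int|\phi|\big(-\operatorname{div}\mathbf X-\mathbf X\cdot E[\mathcal U]\big)\le\int|\mathbf X|\,\big|\nabla\phi-\phi E[\mathcal U]\big|.\tag{3.2}$$

**Lemma 3.1.** *There are $\eta_0,C>0$ such that every $0\le\rho\in C_c^\infty$ with $\int\rho\le8\pi+\eta_0$ satisfies one of the following.*

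*(i) $\|\nabla\rho\|_1\le C\|J\|_1$.*

*(ii) For some $\lambda,z$, we have $\|\rho-U_{\lambda,z}\|_1\le1$ and $\|\nabla(\rho-U_{\lambda,z})\|_1\le C\|J\|_1$.*

*Proof. Step 1: the linear estimate.* Let $Z_0,Z_1,Z_2$ be the derivatives of $U_{\lambda,z}$ with respect to its parameters at $(1,0)$. Let $\zeta_i$ be $Z_i$ times a fixed nonnegative cutoff. Put $\mathcal A\phi=\nabla\phi-\phi E[U]-UE[\phi]$. We claim that
$$\|\nabla\phi\|_1\le C_0\|\mathcal A\phi\|_1\quad\text{if }\phi\in W^{1,1}\text{ and }\textstyle\int\phi\zeta_i=0\text{ for }i=0,1,2.\tag{3.3}$$

With $\mathbf X=x/\langle x\rangle$, the weight on the left of (3.2) is $(3|x|^2-2)\langle x\rangle^{-3}$. This dominates a multiple of $|E[U]|$ outside $B_1$. Hence
$$\|\nabla\phi\|_1\lesssim\|\mathcal A\phi\|_1+\|UE[\phi]\|_1+\|\phi\|_{L^1(B_1)}.\tag{3.4}$$

Suppose that (3.3) fails along $\phi_n$, with $\|\nabla\phi_n\|_1=1$ and $\|\mathcal A\phi_n\|_1\to0$. By (3.1), the fields $E[\phi_n]$ are bounded, and their gradients are bounded in $L^2$. Along a subsequence, $\phi_n\to\phi$ and $E[\phi_n]\to \mathbf B$ in $L^1_{\rm loc}$. Here $\mathbf B$ is bounded, $\operatorname{div}\mathbf B=-\phi$, and $\nabla(\phi/U)=\mathbf B$.

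So $\Psi=\phi/U$ is a Lipschitz solution of $\Delta\Psi+U\Psi=0$. In angular mode $l$, the solution regular at the origin is
$$r^l\,\frac{l+1+(l-1)r^2}{1+r^2}.$$
It grows superlinearly for $l\ge2$. Therefore $\phi\in\operatorname{span}(Z_i)$, and orthogonality gives $\phi=0$ and $\mathbf B=0$. By dominated convergence, the right side of (3.4) for $\phi_n$ tends to zero. This is a contradiction.

*Step 2: compactness.* Take $\eta_0=\min(\frac12,1/C_0)$, and suppose that $\rho_n$ violates both alternatives with $C=n$. The statement is scale invariant, so we may assume $\|\nabla\rho_n\|_1=1$. Then $\|J_n\|_1\to0$ and $\|\rho_nE[\rho_n]\|_1\to1$. Splitting the kernel at distances $\eta$ and $1/\eta$ gives
$$\|\rho_nE[\rho_n]\|_1\lesssim\eta\|\rho_n\|_2^2+\eta+\eta^{-1}\sup_z\int_{B_{1/\eta}(z)}\rho_n.$$
So after translations and extraction, $\rho_n\to\rho_\infty\ne0$ in $L^1_{\rm loc}$.

The fields $E[\rho_n]$ are uniformly bounded and converge to $E[\rho_\infty]$ in $L^1_{\rm loc}$. Thus $\nabla\rho_\infty=\rho_\infty E[\rho_\infty]$. This means that $\rho_\infty=e^v$, with $v$ Lipschitz and $-\Delta v=e^v$. By Chen–Li, $\rho_\infty$ is a steady state. It has mass $8\pi$, so $\limsup\|\rho_n-\rho_\infty\|_1\le\eta_0$.

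The matrix $(\int\zeta_iZ_k)$ is invertible. By the inverse function theorem, we can translate and rescale $\rho_n$ so that $\phi=\rho_n-U$ satisfies $\int\phi\zeta_i=0$ and $\|\phi\|_1\le2\eta_0$. Now $\mathcal A\phi=J_n+\phi E[\phi]$, and (3.1) gives $\|\phi E[\phi]\|_1\le\frac{\eta_0}\pi\|\nabla\phi\|_1$. So (3.3) yields (ii) with $C=2C_0$, a contradiction. ∎

Define the potential, the free energy and the dissipation by
$$v_\rho=-\frac1{2\pi}\log|\cdot|*\rho,\qquad F(\rho)=\int\rho\log\rho-\frac12\int\rho v_\rho,\qquad D=\int_{\rho>0}\frac{|J|^2}\rho.$$
All steady states have the same free energy $F(U)$.

**Proposition 3.2.** *Let $\delta$ be small. Let $0\le\rho\in C_c^\infty(B_1)$ satisfy $\int\rho x=0$ and $|\int\rho-8\pi|+\int\rho|x|^2\le\delta$. Then $\rho=U_{\lambda,z}+\phi$ with*
$$\lambda+|z|\lesssim\sqrt\delta,\quad\|\nabla\phi\|_1\lesssim\sqrt D,\quad\|\phi\|_1\lesssim\sqrt{\delta D},\quad|z|\lesssim\delta+\sqrt{\delta D}.\tag{3.5}$$
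*Moreover, for each $\eta\in(0,\frac14)$,*
$$|F(\rho)-F(U)|\le C_\eta\,\delta^{\frac12-\eta}(\delta+D)^{1/2}.\tag{3.6}$$

*Proof.* We have $\|J\|_1\lesssim\sqrt D$, and $\rho$ has mass at most $1$ outside $B_{\sqrt\delta}$.

In case (i) of Lemma 3.1, (3.1) gives $\delta^{-1/2}\lesssim\|\nabla\rho\|_1\lesssim\sqrt D$. Then (3.5) holds with $\lambda=\sqrt\delta$ and $z=0$.

In case (ii), $\mathcal U=U_{\lambda,z}$ has mass at least $8\pi-3$ in $B_{\sqrt\delta}$. Hence $\lambda+|z|\lesssim\sqrt\delta$. We have $\nabla\phi-\phi E[\mathcal U]=J+\rho E[\phi]$, so (3.2) with $\mathbf X=x-z$ gives
$$\int|\phi|\Big(\frac{4|x-z|^2}{\lambda^2+|x-z|^2}-2\Big)\le\int|x-z|\big(|J|+\rho|E[\phi]|\big)\lesssim\sqrt{\delta D}.$$
The weight exceeds $1$ outside $B_{2\lambda}(z)$. Inside that ball, $\int|\phi|\le2\lambda\|\nabla\phi\|_1$ by (3.1). This bounds $\|\phi\|_1$. Finally, $8\pi z=-\int\phi x$, and $|\phi|\lesssim\delta|x|^{-4}$ outside $B_1$. This proves (3.5).

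For (3.6), put $Q=\sqrt{\delta(\delta+D)}\ge\delta$. In both cases $\|\phi\|_1\lesssim\min(1,Q)$ and $\|\phi\|_2\lesssim Q\delta^{-1/2}$. Hölder's inequality and the tail bound give
$$\|\phi\|_{1+\eta}+\int|\phi|^{1-\eta}+\int|\phi|^{1+\eta}\lesssim Q\delta^{-\eta},\qquad\int|\phi(x)|\,\big|\log|x-x'|\big|\,dx\lesssim Q\delta^{-\eta}\log(2+|x'|).$$
With $\mathcal U=U_{\lambda,z}$ we have, uniformly in $\lambda\le1$,
$$|\rho\log\rho-\mathcal U\log\mathcal U|\lesssim|\phi|^{1-\eta}+|\phi|^{1+\eta}+|\phi|\log_+\mathcal U,\qquad |v_{\mathcal U}|+\log_+\mathcal U\lesssim1+\big|\log|x-z|\big|.$$
Hence each term in
$$F(\rho)-F(\mathcal U)=\int(\rho\log\rho-\mathcal U\log\mathcal U)-\int\phi v_{\mathcal U}-\frac12\int\phi v_\phi$$
is $O(Q\delta^{-\eta})$. ∎

No lower bound on $\lambda$ enters these estimates. This matters because none is known a priori.

## 4. The excess and the dissipation

Near $\xi_j$ we use the variable $x=y-\xi_j(s)$. Put
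$$\chi_j=\chi(y-\xi_j),\quad\rho_j(x,s)=\chi(x)w(\xi_j+x,s),\quad w_o=\Big(1-\sum_j\chi_j\Big)w,\quad M_j=\int\rho_j,\quad V_j=\int\rho_j|x|^2 .$$
Define the excess
$$d(s)=\sum_j\big(|M_j-8\pi|+V_j\big)+\int w_o\langle y\rangle^{-4}.$$
By Proposition 2.2 and (2.3), $d(s)\to0$ and $d(s)\ge ce^{-s}$. We work with the envelope
$$\delta(s)=\sup_{s'\ge s_0}e^{-[s-s']}d(s'),\qquad[\sigma]=\max\big(\tfrac32\sigma,-\tfrac14\sigma\big),\qquad L(s)=\log\frac1{\delta(s)}.$$
The function $[\cdot]$ is subadditive, so
$$ce^{-s}\le d(s)\le\delta(s)\to0,\qquad\delta(s')\le e^{[s-s']}\delta(s).\tag{4.1}$$

From now on $s$ is large. We write $\bar O(g)$ or $\bar o(g)$ for a function whose $L^1(s,s+1)$ norm is $O(g(s))$ or $o(g(s))$, respectively.

### The local equation

The mass of $w$ in the annulus $r_0/4\le|y-\xi_j|\le5r_0$ is $O(\delta)$. Lemma 2.1 bounds the drift and its derivatives in the interior of this annulus. Linear parabolic estimates and (4.1) then give
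$$|w|+|\nabla w|\lesssim\delta\quad\text{for }r_0/2\le|y-\xi_j|\le4r_0.\tag{4.2}$$

Let $E_k=E[\chi_kw]+4(y-\xi_k)/|y-\xi_k|^2$. Expand the kernel about $\xi_k$, and use (4.2) and $\int\rho_kx=0$. Note also that $\int w_o\langle y\rangle^{-1}\lesssim\delta^{1/4}$ by Hölder's inequality. We obtain
$$|E_k|+|\nabla E_k|\lesssim\delta\ \text{ outside }B_{r_0}(\xi_k),\qquad|E[w_o]|+|\nabla E[w_o]|\lesssim\delta^{1/4}\ \text{ on }B_{3r_0}(\xi_j).\tag{4.3}$$

Put
$$b_j(x)=\frac y2-4\sum_{k\ne j}\frac{y-\xi_k}{|y-\xi_k|^2},\qquad\beta=b_j+E[w_o]+\sum_{k\ne j}E_k-\dot\xi_j .$$
Then $b_j(0)=\nabla_{\xi_j}W$. Since $\operatorname{div}b_j=1$, there is a traceless quadratic form $q_j$, smooth in $\xi$, with
$$2x\cdot(b_j(x)-b_j(0))=|x|^2+q_j(x)+O(|x|^3).\tag{4.4}$$

In the moving frame, $w$ has drift $E[\rho_j]+\beta$. So $\rho=\rho_j$ solves
$$\partial_s\rho=\nabla\cdot(J-\rho\beta)+\mathcal R,\qquad\mathcal R=-2\nabla\chi\cdot\nabla w-w\Delta\chi+w\nabla\chi\cdot(E[\rho]+\beta)=O(\delta).\tag{4.5}$$
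Differentiating $\int\rho x=0$ gives $\int\rho\beta=O(\delta)$, and hence $\beta(0)=O(\sqrt\delta)$. Therefore
$$|\beta(x)|\lesssim|x|+\sqrt\delta,\qquad\dot\xi=\nabla W(\xi)+O(\delta^{1/4}).\tag{4.6}$$

In particular, $\frac d{ds}W(\xi)=|\nabla W(\xi)|^2+o(1)$. Each regular value of $W$ can eventually be crossed only upwards, so $W(\xi(s))$ converges, by Sard's theorem. Hence $\int_s^{s+1}|\nabla W(\xi)|^2\to0$. Since $\xi$ is Lipschitz,
$$\nabla W(\xi(s))\to0,\qquad\dot\xi(s)\to0.\tag{4.7}$$

**Proposition 4.1.** *The dissipation $D_j$ of $\rho_j$ satisfies $\int_s^{s+1}D_j\lesssim\delta(s)^{0.99}$.*

*Proof.* By (4.5),
$$\frac d{ds}F(\rho)=-D+\int\beta\cdot J+\int\mathcal R\,(1+\log\rho-v_\rho).$$
The second term is $O(\sqrt{\delta D})$ by (4.6).

On the support of $\nabla\chi$ we have $v_\rho=O(1)$, $\log\rho=4\log\zeta+\log w$, and $\mathcal R=-2\nabla\chi\cdot\nabla w+O(\zeta^2w)$. Also
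$$\int\nabla\chi\cdot\nabla w\,\log w=-\int\Delta\chi\,(w\log w-w).$$
So the third term is $O(\delta L)$ by (4.2). Thus
$$\frac d{ds}F(\rho)\le-\tfrac12D+C\delta L.\tag{4.8}$$

Fix $s$ and put $f=\delta(s)^{-0.99}(F(\rho)-F(U))$. By (3.6) with $\eta=0.005$, we have $\dot f\le C-cf^2$ on $[s-1,s+2]$. This forces $|f|\le C'$ on $[s,s+1]$. Indeed, a large negative value would make $f$ blow up forwards within unit time, and a large positive value would do so backwards. Now integrate (4.8). ∎

### Good times

Call $s$ *good* if $D_j(s)\le\delta(s)^{4/5}$ for all $j$, and *bad* otherwise. By Proposition 4.1,
$$|\{\text{bad times in }[s,s+1]\}|\lesssim\delta(s)^{0.19}.\tag{4.9}$$
At good times, Proposition 3.2 gives $\rho_j=U_{\epsilon_j,z_j}+\phi_j$ with
$$\|\phi_j\|_1+|z_j|\lesssim\delta^{9/10},\qquad\|E[\phi_j]\|_\infty\lesssim\delta^{2/5},\qquad\epsilon_j^2\lesssim\delta/L.\tag{4.10}$$
For the last bound, use $\epsilon_j\lesssim\sqrt\delta$ to get
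$$\epsilon_j^2L\lesssim\int_{|x-z_j|<\delta^{1/20}}U_{\epsilon_j,z_j}|x-z_j|^2\lesssim V_j+|z_j|^2+\delta^{1/10}\|\phi_j\|_1\lesssim\delta.$$

These bounds persist at nearby times with doubled constants, so we may choose $\epsilon_j$ and $z_j$ measurably. At bad times we set $\epsilon_j=0$. With the convention that $\epsilon^2\log\epsilon=0$ at $\epsilon=0$, (4.10) implies
$$\epsilon_j^2\log(\delta/\epsilon_j^2)=o(\delta).\tag{4.11}$$

## 5. The outer operator

In this section $\xi$ ranges over a small compact neighbourhood of $\mathcal C$, and all estimates are uniform in $\xi$. We call the points $\xi_j$ poles. Put
$$r=\min_j|y-\xi_j|,\qquad\omega_{a,m}=\min(r^a,\langle y\rangle^{-m}),\qquad\mu=e^{|y|^2/4}\prod_j|y-\xi_j|^{-4}.$$
Then $\mathcal L=\mu^{-1}\nabla\cdot\mu\nabla$. Since $\Delta\log\mu=1$ away from the poles, $\mathcal L\mu^{-1}=-\mu^{-1}$.

Near $\xi_j$ we have $\mathcal L=\mathcal L_0+b_j\cdot\nabla$, where $\mathcal L_0=\Delta-4|x|^{-2}x\cdot\nabla$. Direct computation gives
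$$\mathcal L_0|x|^a=a(a-4)|x|^{a-2},\qquad\mathcal L_0(|x|^2q_j)=-4q_j,\qquad\mathcal L_0(|x|^4\log|x|^2)=8|x|^2.\tag{5.1}$$

For $m\geq1$ and a large constant $C_m$, the function
$$\Omega_m=C_m\mu^{-1}-\sum_j\chi_jr^{9/2}+\Big(1-\sum_j\chi_j\Big)\langle y\rangle^{-m}$$
satisfies
$$\Omega_m\asymp\omega_{4,m},\qquad\mathcal L\Omega_m\le-c\,\omega_{5/2,m}.\tag{5.2}$$
Indeed, the second term gives the inequality near the poles, the third gives it near infinity, and the first gives it on the remaining compact set.

For $\xi'$ near $\xi$, let $\Xi(y)=y+\sum_j\chi_j(y)(\xi_j'-\xi_j)$. Call a function $f(y;\xi)$, smooth in $y$ off the poles, *admissible* if for every $m$,
$$|f|\lesssim\omega_{5/2,m},\qquad|\nabla f|\lesssim\omega_{3/2,m},\qquad|f(\Xi(y);\xi')-f(y;\xi)|\lesssim|\xi'-\xi|\,\omega_{5/2,m}.$$

**Lemma 5.1.** *For admissible $f$, the equation $\mathcal L\varphi=f$ has a unique continuous solution that vanishes at the poles and at infinity. For every $m$,*
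$$|\nabla^i\varphi|\lesssim\omega_{4-i,m}\ \ (i\le2),\qquad|\varphi(\Xi(y);\xi')-\varphi(y;\xi)|\lesssim|\xi'-\xi|\,\omega_{4,m},\qquad|\partial_\xi\varphi|\lesssim\omega_{3,m}.$$
*The circular mean $\bar\varphi$ about $\xi_k$ satisfies $\bar\varphi'(r)=4A_kr^3+O(r^{7/2})$, where $A_k$ is Lipschitz in $\xi$.*

*Proof.* Solve the Dirichlet problem with zero boundary data on $B_R\setminus\bigcup_j B_{1/R}(\xi_j)$. By (5.2) and the maximum principle, $|\varphi|\le C\Omega_m$. Let $R\to\infty$. Schauder estimates on balls of radius $\frac12\min(r,\langle y\rangle^{-1})$ give the derivative bounds, because $m$ is arbitrary. Uniqueness follows from the maximum principle.

The map $\Xi$ is a translation near each pole and the identity near infinity. So the pull-back by $\Xi$ of the operator for $\xi'$ differs from $\mathcal L$ by an operator with coefficients $O(|\xi'-\xi|)$, which is of first order near the poles. Consequently
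$$\big|\mathcal L\big(\varphi(\Xi(\cdot);\xi')-\varphi(\cdot;\xi)\big)\big|\lesssim|\xi'-\xi|\,\omega_{5/2,m}.$$
The barrier $\Omega_m$ gives the second estimate, and the third follows.

Finally, $r^3(r^{-3}\bar\varphi')'=\overline{f-b_k\cdot\nabla\varphi}=O(r^{5/2})$. Integration gives the expansion. The coefficient $A_k=\lim\bar\varphi/r^4$ is Lipschitz in $\xi$ by the second estimate. ∎

### The functions $h_j$ and the matrix $K$

Apply the lemma with $f=-\mathcal L\chi_j$ and put $h_j=\chi_j+\varphi$. This gives (1.3), with $K$ Lipschitz in $\xi$. Off the poles, $h_j>0$ and $\sum_jh_j<1$.

Near a pole, $r^4+r^{9/2}$ is a subsolution. So a positive solution that vanishes at that pole is at least $cr^4$ nearby. Applying this to $h_j$ and to $1-\sum_jh_j$ gives
$$K_{jk}<0\ \ (j\ne k),\qquad\sum_jK_{jk}\ge c>0.\tag{5.3}$$

Near infinity, comparison gives $h_j\lesssim\mu^{-1}$, and hence $|\nabla h_j|\lesssim|y|\mu^{-1}$. Green's formula therefore yields
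$$\int\mu\,\nabla h_j\cdot\nabla h_k=\frac\pi4K_{jk}\lim_{y\to\xi_k}|y-\xi_k|^4\mu(y).$$
So $K$ is similar to a positive definite symmetric matrix.

By (5.3) and Perron–Frobenius, its least eigenvalue $\kappa$ is simple and has positive left and right eigenvectors $\ell$ and $\mathbf e$. We normalize them by $\sum_j\ell_j=1$ and $\ell\cdot\mathbf e=1$. Then $\kappa$, $\ell$ and $\mathbf e$ are Lipschitz in $\xi$.

### The functions $g_j$ and the matrix $H$

Put
$$\Theta_j=\chi_j|y-\xi_j|^2,\qquad f_j=(\mathcal L-b_j(0)\cdot\nabla)\Theta_j+4h_j,\qquad\Pi_j=\chi_j\big(\tfrac18|x|^4\log|x|^2-\tfrac14|x|^2q_j\big).$$
By (4.4), $f_j=|x|^2+q_j+O(|x|^3)$ near $\xi_j$. By (5.1), the function $f_j-\mathcal L\Pi_j$ is admissible. Adding $\Pi_j$ to the corresponding solution from Lemma 5.1 gives $g_j$ with $\mathcal Lg_j=f_j$.

The circular mean of $g_j$ about $\xi_k$ has the form
$$\bar g_j=\tfrac18r^4\Big(\mathbf 1_{j=k}\big(\log r^2-\tfrac32\big)-H_{jk}\Big)+O(r^{9/2}),\tag{5.4}$$
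and this expansion may be differentiated once. It defines a matrix $H(\xi)$, Lipschitz in $\xi$.

## 6. Moment identities

A bubble of scale $\epsilon$ acts on test functions through the source
$$S_\epsilon[\psi]=\int U_\epsilon\,\frac{4\epsilon^2}{\epsilon^2+|x|^2}\,\frac{x\cdot\nabla\psi}{|x|^2}\,dx,\qquad S_0=0 .$$
This depends only on the circular mean of $\psi$. Since
$$\int_0^\infty\frac{\theta\,d\theta}{(1+\theta)^3}=\int_0^\infty\frac{\theta\log\theta\,d\theta}{(1+\theta)^3}=\frac12,$$
we have
$$S_\epsilon[|x|^4]=64\pi\epsilon^2,\qquad S_\epsilon[|x|^4\log|x|^2]=64\pi\epsilon^2\big(\log\epsilon^2+\tfrac32\big).\tag{6.1}$$
Also $S_\epsilon[\psi]=O(\epsilon^2)$ if $\bar\psi'=O(r^3)$, and $S_\epsilon[\psi]=O(\epsilon^{5/2})$ if $\bar\psi'=O(r^{7/2})$.

Fix $\alpha=1.98$.

**Lemma 6.1.** *Let $\psi(\cdot,s)\in C^2(\mathbb R^2)$ satisfy $\nabla\psi(0)=0$ and $|\nabla^2\psi|\le|x|^\alpha$. Then, uniformly in $\psi$,*
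$$I:=\int\rho_j\nabla\psi\cdot\Big(E[\rho_j]+\frac{4x}{|x|^2}\Big)=S_{\epsilon_j}[\psi]+\bar O(\delta^{7/6}).$$

*Proof.* We drop the index $j$. By (2.1), $|I|\lesssim\int\rho|x|^\alpha\lesssim\delta^{0.99}$. By (4.9), the bad times contribute $\bar O(\delta^{1.18})$.

At a good time, put $x'=x-z$ and $k(x)=4x\cdot\nabla\psi(x)/|x|^2$. Since $\int\rho E[\rho]=0$,
$$I=\int\rho\,(\nabla\psi(x)-\nabla\psi(z))\cdot\Big(E[\phi]-\frac{4x'}{\epsilon^2+|x'|^2}\Big)+\int\rho\,k(x).$$
The term with $E[\phi]$ is $O(\delta^{7/5})$ by (4.10). The hypothesis on $\psi$ gives
$$|x'|^{-1}|\nabla\psi(x)-\nabla\psi(z)-\nabla\psi(x')|+|k(x)-k(x')|\lesssim|z|(|x|+|z|)^{\alpha-1}.$$
The integral of the right side against $\rho$ is $O(\delta^{1.39})$. Hence
$$I=\int\rho\,\frac{\epsilon^2k(x')}{\epsilon^2+|x'|^2}+O(\delta^{1.39}).$$
The fraction is $O(\epsilon^\alpha)$. Replacing $\rho$ by $U_{\epsilon,z}$ therefore costs $O(\delta^{1.89})$, and it produces $S_\epsilon[\psi]$. ∎

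Put $X=\int w\,\omega_{5/2,4}$ and $G=\int w\,\Omega_4$. Then $G\lesssim X\lesssim\int w\,\omega_{2,4}\lesssim\delta$.

**Lemma 6.2.** *Let $\varphi(y;\xi)$ be bounded, $C^2$ in $y$ and Lipschitz in $\xi$. Suppose that*
$$|\nabla\varphi|\lesssim\omega_{\alpha+1,5},\qquad |\nabla^2\varphi|\lesssim\omega_{\alpha,5},\qquad|\partial_\xi\varphi|\lesssim\omega_{5/2,4}.$$
*Then*
$$\frac d{ds}\int w\varphi=\int w\,\mathcal L\varphi+\sum_kS_{\epsilon_k}[\varphi(\xi_k+\cdot)]+O(|\dot\xi|X)+\bar O(\delta^{7/6}).$$
*In particular this applies to $h_j$, $g_j$ and $\Omega_4$.*

*Proof.* By (2.4), the left side equals
$$\int w\,\mathcal L\varphi+O(|\dot\xi|X)+\int w\nabla\varphi\cdot\Big(E[w_o]+\sum_kE_k\Big).$$
In the last integral, write $w=w_o+\sum_j\chi_jw$. Lemma 6.1 handles the pairing of $\chi_kw$ with $E_k$.

For the pairing of $w_o$ with $E[w_o]$, use (2.1). When $|y|\le|y'|$, the kernel is bounded by
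$$C\langle y\rangle^{-5}\langle y-y'\rangle^{-1}\lesssim\langle y\rangle^{-4}\langle y'\rangle^{-1}.$$
So this term is $O(\delta^{5/4})$. All other pairings are $O(\delta^{5/4})$ by (4.3). ∎

Define the *excess masses*
$$a_j=\int wh_j-8\pi,\qquad a=\sum_ja_j.$$
Then $a_j=M_j-8\pi+O(G)=O(\delta)$. Lemma 6.2, (1.3) and (6.1) give our first main identity:
$$\dot a_j=-2\pi\sum_kK_{jk}\epsilon_k^2+O(|\dot\xi|X)+\bar O(\delta^{7/6}).\tag{6.2}$$
By (4.7) and (4.10), it implies $\dot a_j=\bar o(\delta)$.

Next we differentiate $V_j=\int w\Theta_j$ in the moving frame:
$$\dot V_j=\int w\big(\Delta\Theta_j+(E[\rho_j]+\beta)\cdot\nabla\Theta_j\big),\qquad\nabla\Theta_j=2x\chi+|x|^2\nabla\chi.$$
We use three facts.

* By (2.1), $2\int\rho_jx\cdot E[\rho_j]=-M_j^2/2\pi=32\pi-8M_j+O(\delta^2)$.
* On the support of $\nabla\chi$, $E[\rho_j]=-4x/|x|^2+O(\delta)$.
* We have $\beta=\beta(0)+b_j-b_j(0)+O(\delta^{1/4}|x|)$. The constant $\beta(0)$ contributes $O(\delta^{3/2})$, because $\int\rho_jx=0$.

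Therefore
$$\dot V_j=-4a_j+\int wf_j+O(\delta^{5/4}).\tag{6.3}$$
In particular, $\dot V_j=O(\delta)$.

Put $Y_j=V_j-\int wg_j$. Since $\mathcal Lg_j=f_j$, Lemma 6.2, (5.4) and (6.1) give our second main identity:
$$\dot Y_j=-4a_j+8\pi\epsilon_j^2\log\epsilon_j^{-2}+8\pi\sum_kH_{jk}\epsilon_k^2+O(|\dot\xi|\delta)+\bar O(\delta^{7/6}).\tag{6.4}$$

## 7. The excess mass controls the excess

The next proposition excludes exponential decay of $\delta$ in $s$. Positivity is essential here, since sign-changing solutions with faster rates exist [7].

**Proposition 7.1.** *For large $s$,*
$$a\asymp\delta,\qquad G(s)+\int_s^{s+1}X\lesssim\frac\delta L.$$
*Moreover, $a(s+\sigma)/a(s)\to1$ locally uniformly in $\sigma$.*

*Proof. Step 1: a nonnegative test function.* For a small fixed $R<r_0$, put $\theta=|x|^2/R^2$ and
$$\vartheta_j=|x|^2(1-\theta)_+^3\big(1+\tfrac14q_j(x)\big),\qquad0\le\vartheta_j\le\tfrac54|x|^2.$$
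For $\theta\le1$, (5.1) gives
$$\mathcal L_0\big(|x|^2(1-\theta)^3\big)=-4+36\theta^2-32\theta^3\ge-4+4\theta^2.$$
The part of $\vartheta_j$ containing $q_j$ contributes $-q_j+O(R^2\theta^2)$ to $\mathcal L_0\vartheta_j$. This cancels the term $q_j$ in (4.4). So on $B_R$,
$$4h_j+(\mathcal L-b_j(0)\cdot\nabla)\vartheta_j\ge|x|^2+4\theta^2-C|x|^3-CR^2\theta^2\ge\tfrac34|x|^2 .$$
Outside $B_R$, the left side equals $4h_j$.

Let $P_j=\int w\vartheta_j$ and $Q_j=\int w\min(|y-\xi_j|^2,h_j)$. Both are nonnegative. Add (6.3) to Lemma 6.2 applied to $\vartheta_j-\Theta_j=O(|x|^4)$. Using (4.7), (4.10) and $\dot a_j=\bar o(\delta)$, we get
$$\frac d{ds}(P_j-8a_j)\ge\frac12(P_j-8a_j)+\frac18Q_j+\bar o(\delta).$$
Integrate against $e^{-(s'-s)/2}$ over $s'\ge s$. On that range, $\delta(s')\le e^{(s'-s)/4}\delta(s)$. Hence
$$P_j(s)+c\int_s^{s+1}Q_j\le8a_j(s)+o(\delta(s)).\tag{7.1}$$
In particular, $a_j\ge-o(\delta)$.

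*Step 2: the outer part.* We have $\mathcal L\Omega_4=(-2+o(1))\Omega_4$ as $|y|\to\infty$. On any fixed ball, $\mathcal L\Omega_4\le0$ and $\Omega_4\lesssim\sum_j\min(|y-\xi_j|^2,h_j)$. So Lemma 6.2 gives
$$\dot G\le-\tfrac74G+C\sum_jQ_j+\bar o(\delta).$$
Integrate forwards from a fixed time. For $s'\le s$, use (7.1) together with
$$a(s')\le a(s)+\int_{s'}^s|\dot a|,\qquad\delta(s')\le e^{3(s-s')/2}\delta(s).$$
Since $\frac32<\frac74$, we obtain $G\le Ca+o(\delta)$. Also $d\lesssim\sum_j(|a_j|+P_j)+G$. Therefore
$$d\le Ca+o(\delta).\tag{7.2}$$

*Step 3: removing the envelope.* Let $s'$ attain the supremum defining $\delta(s)$. Since $\delta(s)\ge ce^{-s}$, we have $s'\ge s/3-C$.

For $\sigma$ between $s$ and $s'$, (4.1) gives $\delta(\sigma)\le e^{-[\sigma-s']}d(s')$. In particular $\delta(s')=d(s')$, so (7.2) yields $a(s')\ge c\,d(s')$. Summing $\dot a=\bar o(\delta)$ between $s'$ and $s$ gives $|a(s)-a(s')|=o(d(s'))$. Hence $a(s)\gtrsim d(s')\ge\delta(s)$.

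Thus $a\asymp\delta$ and $\dot a=\bar o(a)$. This proves the slow variation of $a$. It also gives $\delta(s')\le C_\eta e^{\eta|s-s'|}\delta(s)$ for every $\eta>0$, and the same bound for $\delta/L$.

Finally, Lemma 6.2, (5.2), (4.7) and (4.10) give $\dot G\le-cX+\bar O(\delta/L)$. Since $G\lesssim X$, integration proves the remaining estimate. ∎

## 8. The leading-order law and convergence of the configuration

**Lemma 8.1.** *At good times, $V_j=8\pi\epsilon_j^2L+o(\delta)$.*

*Proof.* We drop the index $j$. We use a backward Gaussian test function, in the spirit of [21]. The functions
$$\Psi_\sigma(x)=|x|^2-4\sigma\big(1-e^{-|x|^2/4\sigma}\big)$$
solve $\partial_\sigma\Psi=\mathcal L_0\Psi$. They satisfy
$$0\le\Psi_\sigma\le\frac{|x|^4}{8\sigma},\qquad|\nabla\Psi_\sigma|\le2|x|,\qquad|\nabla^2\Psi_\sigma|\lesssim\min(1,|x|^2/\sigma).$$
By dominated convergence, $S_\epsilon[\Psi_\sigma]=(8\pi+o(1))\epsilon^2/\sigma$ as $\epsilon^2/\sigma\to0$.

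Fix $\sigma_1\in(0,1)$ and a good time $s$. Put $\tau=\delta(s)^{1/8}$. Test (4.5) on $[s-\sigma_1,s]$ with $\Psi_{\tau+s-s'}$. There are three error terms.

* The terms with $\beta$ and $\mathcal R$ contribute $O(\sigma_1\delta)$.
* The error from Lemma 6.1 is $O(\delta^{7/6}/\tau)=o(\delta)$.
* The initial term is $O(G/\sigma_1)=o(\delta)$, by Proposition 7.1.

Hence
$$\int\rho(s)\Psi_\tau=\int_0^{\sigma_1}\frac{8\pi\epsilon(s-\sigma)^2}{\tau+\sigma}\,d\sigma+O(\sigma_1\delta)+o(\delta).$$

On the other hand, $|x|^2-\Psi_\tau$ is even, is bounded by $4\tau$, and has bounded Hessian. So (4.10) and (4.11) give
$$V-\int\rho\Psi_\tau=8\pi\epsilon^2\log\frac\tau{\epsilon^2}+O\big(\epsilon^2+|z|^2+\tau\|\phi\|_1\big)=7\pi\epsilon^2L+o(\delta).$$
Adding the two relations,
$$V(s)=\frac78\cdot8\pi\epsilon(s)^2L+\int_0^{\sigma_1}\frac{8\pi\epsilon(s-\sigma)^2}{\tau+\sigma}\,d\sigma+O(\sigma_1\delta)+o(\delta).\tag{8.1}$$

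Let $\Delta_*$ be the upper limit of $|8\pi\epsilon^2L-V|/a$ along good times. It is finite by (4.10). The measure $d\sigma/(\tau+\sigma)$ on $[0,\sigma_1]$ has mass $(\frac18+o(1))L$. By (4.9), the bad times carry only $O(\delta^{0.19}/\tau)=o(1)$ of it. Also $V(s-\sigma)=V(s)+O(\sigma_1\delta)$, and $a$ and $L$ change by factors $1+o(1)$ on this interval.

So (8.1) gives $\frac78\Delta_*\le\frac18\Delta_*+C\sigma_1$. Letting $\sigma_1\to0$ shows that $\Delta_*=0$. ∎

We have $\int w|g_j|\lesssim\int w\,\omega_{3,4}\lesssim\sqrt{\delta G}=o(\delta)$, so $Y_j=V_j+o(\delta)$. By Lemma 8.1, (4.9) and (4.11), identity (6.4) becomes
$$\frac d{ds}(Y_j-4a_j)=(Y_j-4a_j)+\bar o(\delta).$$
Integrating backwards from infinity, we conclude that
$$Y_j-4a_j=o(\delta)\ \text{ at all times},\qquad a_j=2\pi\epsilon_j^2L+o(\delta)\ \text{ at good times}.\tag{8.2}$$

Insert this in (6.2), and use $X=\bar O(\delta/L)$ and $\dot\xi\to0$. For $\mathbf a=(a_1,\dots,a_N)$ we obtain
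$$\dot{\mathbf a}=-\frac1LK(\xi)\,\mathbf a+\bar o(\delta/L).\tag{8.3}$$
Sum the components and use (5.3) and $a_j\ge-o(\delta)$. This gives $\frac d{ds}\log\frac1a\ge c/L+\bar o(1/L)$. Since $L=\log\frac1a+O(1)$, it follows that
$$\delta(s)\lesssim e^{-c\sqrt s}.\tag{8.4}$$

**Lemma 8.2.** *We have $\int^\infty|\dot\xi|<\infty$, and $\xi(s)$ converges to a critical point $p$ of $W$. If $p$ is nondegenerate modulo rotations, then $|\xi(s)-p|\lesssim s^{-2}$. In all cases,*
$$\frac{\mathbf a}{\ell(p)\cdot\mathbf a}\to\mathbf e(p).$$

*Proof.* We use Łojasiewicz's argument with a forcing term, as in [12]. Let $W_\infty=\lim W(\xi(s))$. The limit set of $\xi$ is compact and consists of critical points. So for some $\theta\in(0,\frac12)$ and all large $s$,
$$|W(\xi)-W_\infty|^{1-\theta}\lesssim|\nabla W(\xi)|.$$

Choose $n$ with $(2n-1)(1-\theta)\ge n$. By (4.6) and (8.4), eventually $|\dot\xi-\nabla W|\le s^{-n}$. Put
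$$\Phi=W_\infty-W(\xi)+\int_s^\infty\sigma^{-2n}\,d\sigma,\qquad \mathcal V=|\nabla W(\xi)|+s^{-n}\ge|\dot\xi|.$$
Then $-\dot\Phi\ge\frac14\mathcal V^2$, so $\Phi$ decreases to $0$. Also $\Phi^{1-\theta}\lesssim\mathcal V$. Hence $-\frac d{ds}\Phi^\theta\gtrsim|\dot\xi|$, which gives finite length and $|\xi-p|\lesssim\Phi^\theta$.

Moreover $-\dot\Phi\gtrsim\Phi^{2-2\theta}$, so $|\xi-p|\lesssim s^{-\theta/(1-2\theta)}$. If the kernel of $\nabla^2W(p)$ is the tangent space of the rotation orbit, then $|W-W(p)|\lesssim|\nabla W|^2$ near $p$. In that case we may take $\theta=\frac25$.

For the last claim, note that $\ell(p)\cdot\mathbf a\asymp\delta$. Let $\ell'$ be a left eigenvector of $K(p)$ with eigenvalue $\kappa'>\kappa(p)$. By (8.3), the bounded ratio $\varrho=\ell'\cdot\mathbf a/(\ell(p)\cdot\mathbf a)$ satisfies
$$\dot\varrho=-\frac{\kappa'-\kappa(p)}L\,\varrho+\bar o(1/L).$$
Since $L\lesssim s$, we have $\int^\infty ds/L=\infty$, and so $\varrho\to0$. The claim follows because $K(p)$ is diagonalizable. ∎

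## 9. Proof of Theorem 1.1

### The sharp scales

With all quantities evaluated at $p$, define
$$\Gamma=\kappa+\ell\cdot H\mathbf e-\sum_j\ell_j\mathbf e_j\log\mathbf e_j,\qquad c_j(p)=\mathbf e_j^{1/2}\exp\frac{\Gamma-1}2.\tag{9.1}$$
With $\ell$ now evaluated at $\xi(s)$, put
$$A=\ell\cdot\mathbf a\asymp\delta,\qquad\bar\epsilon^2=\sum_j\ell_j\epsilon_j^2,\qquad Z=\sum_j\ell_j(Y_j-4a_j)=o(A).$$

Let $\iota$ denote any function of $s$ that is integrable at infinity. By Lemma 8.2 and (8.4), the errors in (6.2) and (6.4) have the form $A\iota$. So do the terms produced by differentiating $\ell(\xi)$.

Thus (6.2) gives $\dot A=-2\pi\kappa(\xi)\bar\epsilon^2+A\iota$. With this $\iota$, put $\Lambda=\log\frac1A-\int_s^\infty\iota$. Then
$$\Lambda=\log\frac1A+o(1)=L+O(1),\qquad\dot\Lambda=\frac{2\pi\kappa(\xi)\bar\epsilon^2}A\ge0.$$
By (8.2) and Lemma 8.2, at good times
$$\epsilon_j^2=(\mathbf e_j+o(1))\frac A{2\pi\Lambda},\qquad\log\epsilon_j^{-2}=\Lambda+\log(2\pi\Lambda)-\log\mathbf e_j+o(1).\tag{9.2}$$

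Combining (6.2), (6.4) and (9.2) gives
$$\dot Z=-4A+8\pi\bar\epsilon^2\big(\Lambda+\log(2\pi\Lambda)+\Gamma+o(1)\big)+A\iota.$$
This also holds at bad times, where $\bar\epsilon=0$. Multiply by $\kappa(\xi)/4A$:
$$\kappa(\xi)+\frac{\kappa(\xi)\dot Z}{4A}=\dot\Lambda\big(\Lambda+\log(2\pi\Lambda)+\Gamma+o(1)\big)+\iota.$$

We have $Z/A\to0$ and $|\dot A|/A\le\dot\Lambda+|\iota|$, and $\kappa(\xi(s))$ has finite variation. Integration by parts therefore shows that $\int^s\kappa\dot Z/A=o(\Lambda)$. Integrating the identity, we get
$$\Sigma(s)=\tfrac12\Lambda^2+\Lambda\big(\log(2\pi\Lambda)+\Gamma-1+o(1)\big).$$
Equivalently,
$$\sqrt{2\Sigma}=\Lambda+\log(2\pi\Lambda)+\Gamma-1+o(1).$$

Put $\epsilon_j^*=c_j(p)e^{-\sqrt{\Sigma/2}}$. Then $(\epsilon_j^*)^2\asymp\delta/L$ at all times, and (9.2) gives
$$\epsilon_j/\epsilon_j^*\to1\quad\text{along good times}.\tag{9.3}$$

### Convergence at all times: (a) and (b)

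Given $s$, (4.9) provides a good time $s'\in[s,s+C\delta^{0.19}]$. Put $\epsilon=\epsilon_j^*(s)$. For $\psi\in C_c^\infty$, (4.5), (4.6) and Proposition 4.1 give
$$\Big|\int(\rho_j(s')-\rho_j(s))\,\psi(x/\epsilon)\,dx\Big|\lesssim\frac1\epsilon\int_s^{s'}\big(\sqrt{D_j}+\sqrt\delta\big)\lesssim\frac{\delta^{0.59}}\epsilon\to0.$$
By (4.10) and (9.3), $\epsilon^2\rho_j(\epsilon\,\cdot,s')\to U$ in $L^1$. Hence $\hat\rho_s=\epsilon^2\rho_j(\epsilon\,\cdot,s)$ converges weakly to $U$ as $s\to\infty$, and its mass converges to $8\pi$.

So for large $s$, every ball of a small fixed radius has $\hat\rho_s$-mass less than $m_*/2$. Since the mass of $w_o$ on bounded sets tends to zero, Lemma 2.1 bounds $\hat\rho_s$ and all its derivatives uniformly. Thus $\hat\rho_s\to U$ in $L^1\cap L^\infty$ and in $C^\infty_{\rm loc}$. This proves (b).

Return to the original variables, and let $u_j=\chi\big((x-x_j)/\sqrt{T-t}\big)u$. We have shown that
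$$\|u_j-U_{\lambda_j,x_j}\|_1+\lambda_j^2\|u_j-U_{\lambda_j,x_j}\|_\infty\to0.$$
The function $u-\sum_{x_0}\sum_ju_j$ is nonnegative and converges to $u_T$ pointwise off $\mathcal S$. Its mass converges to $\int u_T$. So it converges to $u_T$ in $L^1$.

By Lemma 2.1 at a scale $c\sqrt{T-t}$, this function is also $O((T-t)^{-1})$ uniformly in $x$. Since $\lambda_j^2=o(T-t)$, this proves (a). It also shows that $\|u(t)\|_\infty\sim8\max\lambda_j(t)^{-2}$, with the maximum taken over all bubbles.

### Nondegenerate configurations: (c)

Since $\xi\to p$, we have $\Sigma\sim\kappa(p)s$. In the nondegenerate case, Lemma 8.2 and the Lipschitz continuity of $\kappa$ give $\Sigma=\kappa(p)s+O(1)$.

For $N=1$, $W=|\xi_1|^2/4$, and $p=0$ is nondegenerate. For $N=2$,
$$W=\tfrac18|\xi_1+\xi_2|^2+\tfrac18|\xi_1-\xi_2|^2-4\log|\xi_1-\xi_2|.$$
Its critical points are $p_1=-p_2$ with $|p_1|=2$, and they are nondegenerate modulo rotations.

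### The constant for one bubble: (d)

Let $N=1$ and $\xi=p=0$. Then $h=(1+r^2/4)e^{-r^2/4}=1-r^4/32+\cdots$, so $K=\kappa=1$.

The radial function $\varphi=\Theta-g$ solves $\mathcal L\varphi=-4h$ and vanishes at $0$ and at infinity. The equation reads
$$\big(r^{-3}e^{r^2/4}\varphi'\big)'=-4r^{-3}-r^{-1}.$$
So $\varphi'=e^{-r^2/4}(2r-r^3\log r+C_*r^3)$ for some constant $C_*$. The condition $\int_0^\infty\varphi'=0$ gives
$$4-4(\log4+1-\gamma)+8C_*=0,\qquad\text{that is,}\qquad2C_*=\log4-\gamma.$$

Near the origin,
$$g'=2r-\varphi'=r^3\log r+(\tfrac12-C_*)r^3+o(r^3).$$
On the other hand, (5.4) gives $g'=r^3\log r-\frac{1+H}2r^3+o(r^3)$. Hence $H=\log4-\gamma-2$. By (9.1), $\Gamma-1=H$, and so
$$c_1=e^{H/2}=2e^{-1-\gamma/2}.$$
This agrees with the constant found by spectral methods in [7]. The proofs of Theorem 1.1 and Corollary 1.2 are complete. ∎
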